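\documentclass[11pt]{article}
\usepackage{amsfonts, amsmath, amssymb, amsthm}
\usepackage[T1]{fontenc}
\usepackage[colorlinks=true,citecolor=blue,urlcolor=blue,linkcolor=blue]{hyperref}

\title{On a topological version of the B\'ar\'any--Larman theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}

\newcommand*{\abs}[1]{\lvert #1\rvert}
\newcommand*{\R}{\mathbb{R}}
\newcommand*{\Z}{\mathbb{Z}}
\newcommand*{\RP}{\mathbb{RP}}
\newcommand*{\Sph}{\mathbb{S}^2}
\DeclareMathOperator{\hol}{hol}
\DeclareMathOperator{\rot}{rot}

\begin{document}
\maketitle

\begin{abstract}
B\'ar\'any and Larman proved that $r$ red, $r$ green and $r$ blue points in the plane can be split into $r$ three-coloured triangles with a common point. We prove that this remains true if the triangles are mapped to the plane by an arbitrary continuous map. This settles the planar case of the topological B\'ar\'any--Larman conjecture, which was known only when $r$ or $r+1$ is a prime. The plane can be replaced by any surface except for the sphere, where the number of intersecting triangles that can be guaranteed is exactly $\lceil r/2\rceil$.
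\end{abstract}

\section*{Introduction}
\paragraph{The B\'ar\'any--Larman theorem.}
Suppose we are given three sets of $r$ points in the plane, which we think of as colour classes. B\'ar\'any and Larman \cite{BL} showed that the points can be split into $r$ triangles, each with one vertex of every colour, that have a point in common. They conjectured that the same holds for $d+1$ colour classes of size $r$ in $\R^d$. Results of this kind are called coloured Tverberg theorems. The first one was found by B\'ar\'any, F\"uredi and Lov\'asz \cite{BFL}, who used it to bound the number of halving planes.

\paragraph{Topological version.}
Let $V_1,V_2,V_3$ be disjoint sets of $r$ vertices each, and let
\[X=V_1\ast V_2\ast V_3\]
be the simplicial complex whose triangles have one vertex in each $V_i$. By a surface we mean a connected $2$-manifold without boundary, compact or not.

\begin{definition}
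For a surface $M$, let $t_M(r)$ be the largest integer $t$ such that, for every continuous map $\phi\colon X\to M$, there are $t$ vertex-disjoint triangles of $X$ whose images have a common point.
\end{definition}

The \emph{topological B\'ar\'any--Larman conjecture} says that every continuous map from a join of $d+1$ sets of size $r$ to $\R^d$ sends $r$ disjoint faces to a common point. In the plane it says that $t_{\R^2}(r)=r$. \v{Z}ivaljevi\'c and Vre\'cica \cite{ZV} found $r$ such faces when $r$ is prime and the classes have size $2r-1$. Blagojevi\'c, Matschke and Ziegler \cite{BMZ} proved the conjecture when $r+1$ is prime, and Sober\'on \cite{Sob} recently deduced the case of prime $r$ from their work. These proofs rest on equivariant topology, which is where the primes come from. The first planar case that they leave open is $r=8$. We remove the restriction on $r$.

\begin{theorem}\label{thm:main}
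For every $r\geq 1$ and every surface $M\neq\Sph$, and in particular for $M=\R^2$,
\[t_M(r)=r.\]
\end{theorem}

The sphere has to be excluded.

\begin{theorem}\label{thm:sphere}
For every $r\geq 1$ we have $t_{\Sph}(r)=\lceil r/2\rceil$.
\end{theorem}

The key idea comes from the work of Bukh and Hubard \cite{BH} on Pach's overlap theorem for the same complex $X$. They draw a path from a point $p$ to infinity, and label each edge of $X$ by its intersection number with the path. The three labels on a triangle then tell whether it winds around $p$. This turns a question about a $3$-uniform hypergraph into a question about a graph, which they answer with a Ramsey-type theorem. We make the same reduction, but apply matching theory to the graph. We also borrow their way of handling other surfaces through the universal cover. Winding numbers were brought to Tverberg-type problems by Sch\"oneborn and Ziegler \cite{SZ}.

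In outline, if no $r$ disjoint triangles wind around $p$, then the usual reason is that the graph at $p$ has no large matching. We show that this reason singles out a direction at $p$, and that the directions form a vector field that cannot exist. This step is in the spirit of the topological centrepoint theorem \cite{Kar}. There is also an exceptional reason, and much of our work goes into showing that the vector field has index zero around the places where it occurs. No group actions are used.

We first derive Theorem~\ref{thm:sphere} from Theorem~\ref{thm:main}, which takes a few lines. The proof of Theorem~\ref{thm:main} comes next, and the last section collects remarks and open problems.

\section*{The case $M=\Sph$: proof of Theorem~\ref{thm:sphere}}
\paragraph{Construction.}
Identify $\Sph$ with the boundary of the octahedron with vertices $\pm e_1,\pm e_2,\pm e_3$. Send $\lceil r/2\rceil$ vertices of $V_i$ to $e_i$ and the others to $-e_i$, and extend linearly. Every point $p$ has a non-zero coordinate, say $p_i>0$. A triangle that covers $p$ must then have a vertex that is sent to $e_i$. So at most $\lceil r/2\rceil$ disjoint triangles cover $p$.

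\paragraph{Lower bound.}
Compose $\phi$ with an orthogonal projection $\Sph\to\R^2$. By Theorem~\ref{thm:main}, some point of the plane is covered by $r$ disjoint triangles. It has at most two preimages, and one of them is covered by at least half of these triangles.

\section*{The case $M\neq\Sph$: proof of Theorem~\ref{thm:main}}
We may assume that $r\geq 2$. Put $V=V_1\cup V_2\cup V_3$, and say that the vertices in $V_i$ have \emph{colour} $i$. From now on, a \emph{pair} or a \emph{triple} always consists of vertices of distinct colours.

\paragraph{Patterns.}
A \emph{pattern} $G$ on a three-coloured set of vertices declares some pairs to be \emph{wild}. The other pairs are \emph{tame}, and carry integer labels $g(uv)=-g(vu)$. A \emph{gauge} is an integer-valued function $h$ on the vertices. It changes the labels to
\[g_h(uv)=g(uv)+h(u)-h(v).\]
(This is the switching of gain graphs \cite{Zas}.) Let $H_h$ be the graph formed by the wild pairs and the pairs with $g_h\neq 0$. Writing $\nu$ for the size of a largest matching, put
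\[\mu(G)=\min_h \nu(H_h).\]
A triple $abc$ is \emph{active} if it contains a wild pair or if $g(ab)+g(bc)+g(ca)\neq 0$. This does not depend on the gauge. A \emph{packing} is a family of disjoint active triples. An active triple contains an edge of every $H_h$, so no packing has size larger than $\mu(G)$.

We write $G^e$ for the result of making the pair $e$ wild, and $G-Y$ for the result of deleting the vertices in $Y$. A \emph{specialization} of $G$ is obtained by giving labels to some of its wild pairs.

Patterns arise as follows. Suppose that $\phi\colon X\to\R^2$ is a map under which no $r$ disjoint triangles have a common point. By compactness, all nearby maps have the same property. So we may assume that the edges are drawn as polygonal curves in general position: no edge passes through a vertex, and there are finitely many crossings, at each of which two branches meet transversally.

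Given $p\notin\phi(V)$, choose for each vertex $v$ a real number $\theta(v)$ such that $2\pi\theta(v)$ is an argument of $\phi(v)-p$. Call a pair wild if its edge passes through $p$. For a tame pair $uv$, continue the argument along the edge, starting from $\theta(u)$, and write the final value as $\theta(v)+g(uv)$. This defines a pattern $G_p$. Replacing $\theta$ by $\theta+h$ replaces $g$ by $g_h$, so we may regard the choices of $\theta$ as the gauges of $G_p$. If all the $\theta(v)$ lie in an open interval of length one, then $g(uv)$ is the intersection number of the edge with a ray from $p$, as in \cite{BH}.

The sum of the labels around a triangle is its winding number about $p$. Hence the triangle spanned by an active triple covers $p$, and so
\begin{equation}\label{eq:none}
\begin{gathered}
G_p\text{ has no packing of size }r,\\
G_p-v\text{ has no packing of size }r-1\text{ if $p$ is close to }\phi(v).
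\end{gathered}
\end{equation}
When $p$ moves, we \emph{transport} a gauge by letting each $\theta(v)$ vary continuously. A label can change only when $p$ meets the corresponding edge. In particular, the patterns at the points near $p$ are specializations of $G_p$.

\paragraph{Combinatorial intermezzo.}
We use the theorems of Hall and K\H{o}nig, and the following form of the Tutte--Berge and Gallai--Edmonds theorems (see \cite{LP} or \cite[Section~2.2]{Die}). For every graph $H$ and every set $S$ of its vertices,
\begin{equation}\label{eq:tb}
\nu(H)\leq\abs{S}+\sum_C\bigl\lfloor\abs{C}/2\bigr\rfloor,
\end{equation}
where $C$ runs over the components of $H-S$. Moreover, $S$ can be chosen so that equality holds and every $C$ is factor-critical, meaning that $C-w$ has a perfect matching for each $w\in C$. We call such a set $S$ a \emph{barrier}, and the components its \emph{blocks}. A maximum matching covers $S$, and misses at most one vertex in each block. A block with one vertex is a \emph{single}. In a three-coloured graph, a block with $2m+1>1$ vertices has at most $m$ vertices of each colour, and so it contains all three colours.

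Fix a gauge $h$ of a pattern, a barrier $S$ of $H_h$, and a family of blocks, which we call the \emph{pool}. Labels refer to the gauge $h$. If $v\in S$ forms a triple with vertices $w,w'$ from different blocks, then this triple is active unless $vw$ and $vw'$ are tame and have the same label. An \emph{assignment} of $S$ gives each $v\in S$ two vertices that form an active triple with it, in such a way that all $2\abs{S}$ vertices lie in different blocks of the pool.

For an integer $c$, a \emph{$c$-neighbour} of $v\in S$ is a vertex $w$ in the pool such that the pair $vw$ is wild or has a label other than $c$. For $J\subset S$ and integers $c=(c_v)_{v\in J}$, let $N_c(J)$ be the set of blocks that contain a $c_v$-neighbour of some $v\in J$. We say that \emph{Hall's condition} holds if $\abs{N_c(J)}\geq\abs{J}$ for all $J$ and $c$. The \emph{surplus} of colour $i$ is the number of singles of colour $i$ in the pool minus the number of vertices in $S$ whose colour is not $i$. These notions, and the next lemma, apply equally well to a subset of a barrier.

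\begin{lemma}\label{lem:assign}
Suppose that Hall's condition holds and that no surplus is negative.
\begin{enumerate}
\item[(a)] Let $R$ be a family of blocks whose removal from the pool would leave no surplus negative. Suppose that for each $v\in S$ these blocks contain a vertex of a colour different from that of $v$. If all but one vertex of $S$ can be assigned without using $R$, then $S$ has an assignment that uses at most one block of $R$.
\item[(b)] If two colours have positive surplus, then $S$ has an assignment.
\end{enumerate}
\end{lemma}
\begin{proof}
(a) Suppose not. For each $v\in S$ pick a vertex $u$ of another colour in $R$, and let $c_v$ be the label of $vu$, or any integer if $vu$ is wild. Call an assignment \emph{almost complete} if it omits one vertex of $S$ and does not use $R$.

Consider an almost complete assignment that omits $v$. In each of the two colours other than that of $v$ there is an unused single outside $R$. Neither of these singles forms an active triple with $v$ and a vertex of another unused block, for otherwise we would be done. Hence all pairs from $v$ to the unused blocks, including those in $R$, are tame and have the same label. This label must be $c_v$. So \emph{the omitted vertex $v$ has no $c_v$-neighbour in an unused block}.

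By Hall's theorem, we can choose a $c_v$-neighbour $w(v)$ of each $v\in S$ so that these lie in different blocks. Take an almost complete assignment in which as many vertices $v$ as possible hold their own $w(v)$, and let $v$ be the omitted vertex. The block of $w(v)$ is used by some $v'$. Omit $v'$ instead, and give $v$ the vertex $w(v)$ together with a previously unused single outside $R$ of the third colour. The result is again almost complete. If $v'$ had held $w(v')$, then the block of $w(v')$ would now be unused, which is impossible. So the number of vertices holding their own $w(v)$ has increased, a contradiction.

(b) By induction on $\abs{S}$, all but one vertex of $S$ can be assigned. Let $R$ consist of one unused single in each of the two colours with positive surplus, and apply (a).
\end{proof}

\begin{lemma}\label{lem:pack}
Let $S$ be a barrier of $H_h$, and put $\nu=\nu(H_h)$. Let $Y$ be either empty or a pair whose vertices lie in different blocks, and let the pool consist of the blocks that avoid $Y$. Suppose that there are $n_i\geq\nu$ vertices of colour $i$ outside $Y$, for $i=1,2,3$.
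\begin{enumerate}
\item[(a)] The surplus of colour $i$ is at least $n_i-\nu$. It is larger if $Y$ has a vertex of colour $i$ that is not a single.
\item[(b)] If $S$ has an assignment and $n_j>\nu$, then $G-Y$ has a packing of size $\nu$ in which all uncovered vertices of colours other than $j$ are singles.
\item[(c)] If Hall's condition fails, then changing $h$ on $S$ gives a gauge $h'$ such that $\nu(H_{h'})<\nu$ if $Y=\emptyset$, and $\nu(H_{h'}+Y)\leq\nu$ if $Y$ is a pair.
\end{enumerate}
\end{lemma}
\begin{proof}
(a) The blocks that are not singles contain at most $\nu-\abs{S}$ vertices of colour $i$. So the pool has at least $n_i-\abs{S\cap V_i}-(\nu-\abs{S})$ singles of colour $i$, and one more in the case indicated.

(b) Choose a root in every block. If the block contains an assigned vertex or a vertex of $Y$, then this is the root. In any other block that is not a single, choose a root of colour $j$. Matching the remaining vertices inside their blocks gives $\nu-\abs{S}$ edges. Suppose that $m_i$ of these edges miss colour $i$. Counting the vertices of colour $i$, we find that $n_i-\nu+m_i$ roots of this colour are neither assigned nor in $Y$.

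An edge forms an active triple with every root of the missing colour that lies in another block. For $i\neq j$ the available roots are singles, so any $m_i$ of them will do. For $i=j$ there is a root to spare and each edge rules out at most one root, so we can choose the roots greedily. Together with the assignment, this gives the packing.

(c) Suppose that $\abs{N_c(J)}<\abs{J}$. Change $h$ on $J$ so that every $c_v$ becomes $0$. Consider the union of $J$, the blocks in $N_c(J)$, and the blocks that meet $Y$. It has no edges to the other blocks, and it consists of $J$ and at most $\abs{J}-1+\abs{Y}$ sets of odd size. So \eqref{eq:tb}, applied with $S\setminus J$, gives the bound $\nu-1+\abs{Y}/2$.
\end{proof}

Taking $Y=\emptyset$ and combining the two lemmas, we obtain the following alternative.
\begin{equation}\label{eq:alt}
\parbox{0.85\textwidth}{If all $n_i\geq\nu$ and two of them exceed $\nu$, then either $\nu$ can be decreased by changing $h$ on $S$, or there is a packing as in Lemma~\ref{lem:pack}(b).}
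\end{equation}

\paragraph{Sparse patterns.}
Consider now patterns on $V$. A gauge is \emph{good} if $\nu(H_h)\leq r-1$, and \emph{optimal} if $\nu(H_h)=\mu(G)$. A pattern is \emph{sparse} if it has a good gauge, and \emph{dense} otherwise. The next lemma supplies the `direction' mentioned in the introduction.

\begin{lemma}\label{lem:classes}
There is an equivalence relation $\sim$ on the good gauges of every sparse pattern with the following properties.
\begin{enumerate}
\item[(a)] Adding integer constants to gauges permutes the classes freely and transitively.
\item[(b)] Good gauges that differ at only one vertex are equivalent.
\item[(c)] Two good gauges of $G$ are equivalent for $G$ if and only if they are equivalent for a specialization of $G$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $h_1,h_2$ be good gauges with graphs $H_1,H_2$. Cut $V$ into the two sides $\{h_1=h_2\}$ and $\{h_1\neq h_2\}$. Every pair across the cut is an edge of $H_1$ or of $H_2$. By K\H{o}nig's theorem, the edges of $H_i$ across the cut are covered by a set $K_i$ of at most $r-1$ vertices. There are more than $r$ vertices outside $K_1\cup K_2$, so they have at least two colours, and hence they all lie on one side of the cut. We write $h_1\sim h_2$ if this side is $\{h_1=h_2\}$.

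Three sets of size at most $r-1$ cannot cover $V$. So the side does not change if we replace one of the two covers, and the definition is independent of the covers. Properties (b) and (c) follow at once.

Given a barrier $S_i$ of $H_i$, we may take $K_i$ to consist of $S_i$ and the smaller side of every block. Suppose that a good gauge $h_1'$ differs from $h_1$ only on $S_1$. Then this $K_1$ serves for both $h_1$ and $h_1'$. The two cuts may need different covers $K_2,K_2'$, but a vertex outside $K_1\cup K_2\cup K_2'$ shows that $h_1\sim h_2$ if and only if $h_1'\sim h_2$. By \eqref{eq:alt}, a sequence of such changes turns every good gauge $h$ into an optimal gauge $h^*$. Thus $h_1\sim h_2$ if and only if $h_1^*\sim h_2^*$.

Let now $h_1,h_2$ be optimal. We claim that $h_1-h_2$ is constant on $U=V\setminus(S_1\cup S_2)$. Fix a colour $j$. By \eqref{eq:alt}, some packing of size $\mu(G)$ avoids a triple $W$ whose two vertices of colours other than $j$ are singles of $H_1-S_1$. The packing contains a maximum matching of each $H_i$. So $W\subset U$, and the vertices of $W$ lie in different blocks for both barriers. In particular $h_1-h_2$ is constant on $W$. A vertex $u\in U\cap V_j$ is adjacent to neither of the two singles in $H_1$, and to at most one of them in $H_2$. Hence $h_1-h_2$ is constant on $W\cup(U\cap V_j)$. As $j$ is arbitrary and $W$ has all three colours, the claim follows.

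Finally, fix a vertex $w$ that is left uncovered by some packing of size $\mu(G)$. It lies in $U$ for any two optimal gauges. Therefore $h_1\sim h_2$ if and only if $h_1^*(w)=h_2^*(w)$. This shows that $\sim$ is an equivalence relation, and proves (a).
\end{proof}

\paragraph{Boundary patterns.}
If a point could not leave the sparse patterns without creating a packing of size $r$, then we would be nearly done. However, it can. We say that $G$ is a \emph{boundary pattern} if it is dense, has no packing of size $r$, and equals $F^e$ for a sparse pattern $F$ and a pair $e$.

For example, let $V_1=\{x,a,a'\}$, $V_2=\{y,b,b'\}$ and $V_3=\{z,v,v'\}$. Label the pairs $va'$, $vb'$, $v'a'$, $v'b$ by $1$ and all the others by $0$. Making $xy$ wild gives a boundary pattern. The obstruction is one of parity, of the kind familiar from hypergraph matchings \cite{KM}.

Let $G=F^e$ be a boundary pattern, $h$ a good gauge of $F$, and $S$ a barrier of the corresponding graph of $F$. We call $(e,S,h)$ a \emph{frame} of $G$. Since $G$ is dense, this graph has matching number exactly $r-1$, and the ends of $e$ lie in different blocks. The pool of the frame consists of the other blocks. A non-empty set $J\subset S$ is \emph{tight} if $\abs{N_c(J)}=\abs{J}$ for some $c$. In the next lemma we name the colours so that $e$ has colours $1$ and $2$.

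\begin{lemma}\label{lem:frame}
In every frame Hall's condition holds, and so do the following.
\begin{enumerate}
\item[(a)] If $J$ is tight, then $J$ and $N_c(J)$ contain no vertices of colour $3$. The union $J^*$ of all tight sets is tight or empty. Denote its neighbourhood by $N^*$.
\item[(b)] All blocks are singles. Thus $\abs{S}=r-1$, and $S$ meets every edge other than $e$.
\item[(c)] We can change $h$ on $S$ so that all vertices of $Z=V_3\setminus S$ become isolated. The set $S\cap V_3$ is not empty.
\item[(d)] Call a vertex \emph{live} if it is in the pool, has colour $1$ or $2$, and is not in $N^*$. If $v\in S\cap V_3$ and $a$ is live, then $S-v$ has an assignment that avoids $a$. Every such assignment also avoids a live vertex $b$ of the other colour, and the pairs $va$ and $vb$ are tame and have the same label. The labels from $v$ to the live vertices are not all equal.
\end{enumerate}
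\end{lemma}
\begin{proof}
Apply Lemma~\ref{lem:pack} to $F$ with $Y=e$, so that $(n_1,n_2,n_3)=(r-1,r-1,r)$. Hall's condition holds because $G$ is dense. The set $S$ has no assignment, since a packing of size $r-1$ in $F-e$ would extend to a packing of size $r$ in $G$. The surplus of colour $3$ is positive. So by Lemma~\ref{lem:assign}(b) the other two surpluses are zero, and in particular the ends of $e$ are singles.

(a) By Hall's theorem, each $v\in J$ can be given a $c_v$-neighbour, its \emph{partner}, so that these lie in different blocks. The partners use up $N_c(J)$. Hall's condition holds for $S\setminus J$ and the rest of the pool, and no surplus has decreased. Suppose that the surplus of colour $1$ or $2$ has increased. Then $S\setminus J$ has an assignment by Lemma~\ref{lem:assign}(b). Enough singles remain to give each $v\in J$ one of the colour that it still lacks. These singles are not $c_v$-neighbours of $v$, so we obtain an assignment of $S$, a contradiction.

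Hence neither surplus has increased. This means that each $v\in J$ has colour $1$ or $2$, and that its partner is a single of colour $2$ or $1$ respectively. This proves the first statement. It follows that $c_v$ is the common label of the pairs from $v$ to the vertices of colour $3$ in the pool, and so does not depend on $J$. The usual submodularity argument now shows that a union of tight sets is tight.

We pass to the \emph{reduced problem}, with the set $S^\circ=S\setminus J^*$ and with $N^*$ removed from the pool. Its surpluses in colours $1$ and $2$ are zero, and that in colour $3$ is positive. Every assignment of a subset of $S^\circ$ extends to $J^*$, by means of $N^*$ and unused singles of colour $3$. So $S^\circ$ has no assignment, and in particular it is not empty. By the maximality of $J^*$, Hall's condition in the reduced problem survives the removal of any one block. Lemma~\ref{lem:assign}(b) therefore gives the following, for $v\in S^\circ$ and a block $B$ of the reduced pool.
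\begin{equation}\label{eq:avoid}
\parbox{0.85\textwidth}{If two surpluses are positive after the removal of $v$ and $B$, then $S^\circ-v$ has an assignment that avoids $B$.}
\end{equation}

(b) A block $B$ that is not a single lies in the reduced pool. By \eqref{eq:avoid}, all but one vertex of $S^\circ$ can be assigned without using $B$. Since $B$ has all three colours, Lemma~\ref{lem:assign}(a) with $R=\{B\}$ gives an assignment of $S^\circ$, a contradiction.

(c) We must show that, for each $v\in S$ of colour $1$ or $2$, the pairs from $v$ to $Z$ are tame and have the same label. For $v\in J^*$ we know this already. Suppose that it fails for some $v\in S^\circ$, say of colour $1$. As $\abs{Z}\geq 2$, there are distinct $z,z'\in Z$ such that, for every $w$ of colour $2$ in the pool, one of the triples $vwz$ and $vwz'$ is active.

By \eqref{eq:avoid}, $S^\circ-v$ has an assignment that avoids $z$. It also avoids some $w$ of colour $2$ in the reduced pool. It must use $z'$, or else it would extend to $v$. Omit the vertex that holds $z'$. Now $z$, $z'$ and $w$ are all unused, and after exchanging the names of $z$ and $z'$ if needed, $vwz$ is active. Apply Lemma~\ref{lem:assign}(a) to $S^\circ-v$, with $z$ removed from the reduced pool and with $R=\{w,z'\}$. We get an assignment of $S^\circ-v$ that avoids either $z$ and $w$, or $z$ and $z'$. In the first case we give $w$ and $z$ to $v$. In the second case we give $v$ an unused vertex of colour $2$, together with $z$ or $z'$. Both cases are contradictory.

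If $S$ had no vertex of colour $3$, then \eqref{eq:avoid} and Lemma~\ref{lem:assign}(a), with $R$ consisting of one vertex of $Z$, would give an assignment of $S^\circ$.

(d) The assignment exists by \eqref{eq:avoid}. Any assignment of $S-v$ uses all of $N^*$. It leaves over one vertex of colour $1$ and one of colour $2$ in the pool, because these surpluses are zero. These are $a$ and $b$, and $vab$ is not active since $S$ has no assignment. The last statement is Hall's condition for $\{v\}$ in the reduced problem.
\end{proof}

We define the \emph{canonical gauge} of a frame by changing $h$ on $S$ so that $Z$ is isolated and, for each $v\in S\cap V_3$, the smallest label from $v$ to a live vertex is $0$. By (b), it is a good gauge of $F$. The next lemma says that the canonical gauge is rigid.

\begin{lemma}\label{lem:rigid}
\begin{enumerate}
\item[(a)] The canonical gauges of two frames of the same boundary pattern differ by a constant.
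\item[(b)] If $(e,S,h)$ is a frame of both $G$ and $G^f$, then it gives the same canonical gauge for both.
\item[(c)] Suppose that $(e,S,h)$ and $(f,S,h)$ are frames of $F^e$ and $F^f$, both coming from $F$. If $F^{ef}$ has no packing of size $r$, then the two canonical gauges are equal.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $e$ have colours $1$ and $2$. We first describe the live vertices without reference to the frame. Fix $v\in S\cap V_3$. Then \emph{a vertex $a\in V_1\cup V_2$ is live if and only if some packing of size $r-1$ in the boundary pattern avoids both $a$ and $v$.} Indeed, if $a$ is live, we add to the assignment from Lemma~\ref{lem:frame}(d) the triple formed by $e$ and an unused vertex of $Z$. Conversely, each triple of such a packing contains $e$ or meets $S-v$. As $\abs{S-v}=r-2$, one triple contains $e$ and the others form an assignment of $S-v$, which uses all of $N^*$.

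(a) Let the frames be $(e,S,h)$ and $(f,S',h')$. If $e\neq f$, then $e$ meets $S'\setminus S$ and $f$ meets $S\setminus S'$. There are at least $r+2$ vertices outside $S\cup S'$, so the pairs among them form a $2$-connected graph. All these pairs, except for $e$ when $e=f$, have label $0$ in both gauges. So we may assume that $h=h'$ outside $S\cup S'$.

Put $J=S\setminus S'$. If $J$ is empty, then $S=S'$ and $e=f$. Otherwise, consider the first frame and let $c_u=h(u)-h'(u)$ for $u\in J$. The $c_u$-neighbours of the vertices $u\in J$ lie in $S'\setminus(S\cup e)$, with the possible exception of one end of $f$ when $e\neq f$. In either case there are at most $\abs{J}$ of them. So $J$ is tight, and all the vertices just listed are indeed its neighbours. By Lemma~\ref{lem:frame}(a), the pair $f$ has colours $1$ and $2$, and $S\cap V_3=S'\cap V_3$.

Thus the frames have the same $Z$. Both canonical gauges isolate $Z$, so they differ by a constant on $V_1\cup V_2\cup Z$. The frames also have the same live vertices, so the gauges differ by the same constant on $S\cap V_3$.

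(b) The two canonical gauges agree on $V_1\cup V_2\cup Z$. Fix $v\in S\cap V_3$. We must show that the set of labels from $v$ to the live vertices is the same for both patterns. A vertex that is live for $G$ is live for $G^f$. Conversely, take a label that occurs for $G^f$. By Lemma~\ref{lem:frame}(d), it is carried by $va$ and $vb$, where $a$ and $b$ are left over by an assignment of $S-v$ in $G^f$. Let $J^*$ and $N^*$ refer to $G$. Every vertex of $J^*$, except perhaps the one whose triple contains $f$, holds a vertex of $N^*$ in this assignment. So at most one vertex of $N^*$ is left over, and one of $a,b$ is live for $G$.

(c) Fix $v\in S\cap V_3$. By Lemma~\ref{lem:frame}(d) for $e$, the labels from $v$ are not constant on $V_1\setminus S$, nor on $V_2\setminus S$. By Lemma~\ref{lem:frame}(c) for $f$, the colour that $f$ misses is therefore $3$. So the two canonical gauges agree on $V_1\cup V_2\cup Z$, and by symmetry it suffices to show that every label from $v$ to a live vertex for $e$ also occurs for $f$.

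Such a label is carried by $va$ and $vb$, where $a$ and $b$ are left over by an assignment of $S-v$ that avoids $e$. Let $J^*$ and $N^*$ refer to $f$. If neither $a$ nor $b$ is live for $f$, then both lie in $N^*\cup f$. In our assignment each vertex of $J^*$ holds a vertex of $Z$ and a vertex of $N^*\cup f$. These $\abs{J^*}$ vertices, together with $a$ and $b$, exhaust $N^*\cup f$. In particular, $N^*\cup f$ avoids $e$ and the vertices held by the rest of $S-v$. Give the vertices of $J^*$ partners in $N^*$ instead, keeping their vertices from $Z$. The new assignment avoids both $e$ and $f$. Adding the triple formed by $f$ and $v$, and the triple formed by $e$ and an unused vertex of $Z$, we obtain a packing of size $r$ in $F^{ef}$, a contradiction.
\end{proof}

One more lemma is needed, to deal with the points near the vertices.

\begin{lemma}\label{lem:vertex}
If a pattern $G$ has $r-1$, $r$ and $r$ vertices of the three colours, and has no packing of size $r-1$, then $\mu(G)\leq r-2$.
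\end{lemma}
\begin{proof}
We use induction on $r\geq 2$. Let colour $1$ be the small one. Suppose first that there are no active triples. Choose a gauge that isolates one vertex of colour $1$. Then all pairs of colours $2$ and $3$ have label $0$, so each vertex of colour $1$ has the same label on all its pairs and can be isolated too. Thus $\mu(G)=0$.

Otherwise $r\geq 3$. Let $T$ be an active triple, and let $y$ be its vertex of colour $2$. By induction $\mu(G-T)\leq r-3$, and so $\mu(G-y)\leq r-1$. If $\mu(G-y)\leq r-2$, then $\mu(G)\leq r-1$, and \eqref{eq:alt} rules out equality.

It remains to exclude the case $\mu(G-y)=r-1$. Take an optimal gauge of $G-y$, and add two isolated vertices of colours $1$ and $2$, which form a pair $e$. Making $e$ wild gives a boundary pattern, because a packing of size $r$ would have to use $e$. Apply Lemma~\ref{lem:frame}, with a gauge that isolates $Z$, and extend this gauge to $y$ arbitrarily. Fix $v\in S\cap V_3$ and $z\in Z$.

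For every live vertex $a$ of colour $1$, there is an assignment of $S-v$ that avoids $a$. Since the vertices of $Z$ are interchangeable, it can be chosen to avoid $z$ as well. It is a packing of size $r-2$ in $G$, so neither $ayv$ nor $ayz$ is active. Subtracting the two equations gives $g_h(va)=g_h(yz)-g_h(yv)$, which does not depend on $a$. But by Lemma~\ref{lem:frame}(d), there are at least two labels from $v$ to the live vertices, and each of them occurs in colour $1$.
\end{proof}

\paragraph{Proof in the case $M\neq\RP^2$.}
The universal cover of $M$ is the plane, and $X$ is simply connected. As in \cite{BH}, we lift $\phi$, and so we may assume that $M=\R^2$. Suppose that the theorem fails, so that \eqref{eq:none} holds.

The drawing splits $\R^2\setminus\phi(V)$ into faces, arcs and crossings. On each of them the pattern is constant, up to transport. Let $\Omega$ be the set of points with sparse patterns. It is open, because a specialization of a sparse pattern is sparse. By Lemma~\ref{lem:classes}(a) and (c), the classes of good gauges form a covering space of $\Omega$ on whose fibres $\Z$ acts freely and transitively. Its monodromy is a homomorphism
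\[\hol\colon H_1(\Omega)\to\Z.\]
For a closed curve $\gamma$ and a vertex $v$, let $\rot_v(\gamma)$ be the amount by which $\theta(v)$ changes under transport along $\gamma$. We compare $\hol$ with $\rot_v$ on three kinds of curves.

\emph{A large circle.} Far from the drawing, choose all the $\theta(v)$ close to one another. Then all labels are zero. This gauge stays good along a large circle, and comes back with a constant added. So $\hol=\rot_v$ on the circle, for every $v$.

\emph{A small circle around $\phi(u)$.} Near $\phi(u)$ the pattern $G_p-u$ is constant. By \eqref{eq:none} and Lemma~\ref{lem:vertex}, it has a gauge with matching number at most $r-2$. Any extension of this gauge to $u$ is good throughout a punctured neighbourhood of $\phi(u)$. Transport around the circle changes only $\theta(u)$, so $\hol=0$ by Lemma~\ref{lem:classes}(b). On the other hand, $\rot_u=\pm1$, and $\rot_v=0$ for $v\neq u$.

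\emph{The boundary of the dense set.} The points with dense patterns form a compact union $D$ of faces, arcs and crossings, which stays away from the vertices. Let $\gamma$ be a boundary curve of a thin regular neighbourhood of $D$. It is made of stretches that run beside a dense arc, and of turns around dense crossings. We claim that
\begin{equation}\label{eq:claim}
\hol(\gamma)=\rot_v(\gamma)\qquad\text{for every vertex }v.
\end{equation}

When $\gamma$ runs beside a dense arc, the pattern on this arc is a boundary pattern by \eqref{eq:none}, and we use its canonical gauge. When $\gamma$ meets a sparse arc during a turn around a crossing, the pattern at this crossing is a boundary pattern, and we use its canonical gauge. By Lemma~\ref{lem:rigid}(a), these gauges are well defined up to constants. They are good at the corresponding points of $\gamma$.

Now consider a turn through one face, with sparse pattern $F$, at a dense crossing of the edges $e$ and $f$. The two arcs that bound the face there have the patterns $F^e$ and $F^f$, and the crossing has the pattern $F^{ef}$. We check that the gauges attached to the two arcs differ by a constant.\begin{itemize}
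\item If both arcs are dense, this is Lemma~\ref{lem:rigid}(c), or Lemma~\ref{lem:rigid}(a) when $e=f$.
\item If both arcs are sparse, this is Lemma~\ref{lem:rigid}(a).
\item Suppose that $F^e$ is dense and $F^f$ is sparse. Take a frame $(e,S,h)$ of $F^{ef}$ that comes from $F^f$. By Lemma~\ref{lem:frame}(b), it is also a frame of $F^e$. So Lemma~\ref{lem:rigid}(b) applies.
\end{itemize}
Thus a canonical gauge, transported along $\gamma$, remains canonical up to a constant. It stays good, and comes back with some constant added. This constant is equal to $\hol(\gamma)$ and to every $\rot_v(\gamma)$, which proves \eqref{eq:claim}.

To finish, remove from a large disc the neighbourhood of $D$ and small discs around the vertices. Fix a vertex $v$, and let $W\subset\Omega$ be the component of what remains that is adjacent to the disc around $\phi(v)$. The oriented boundary of $W$ is null-homologous in $W$, so both $\hol$ and $\rot_v$ sum to zero over the boundary curves. But they agree on all of these curves except for the circle around $\phi(v)$, on which they differ. This contradiction completes the proof.

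\paragraph{Proof in the case $M=\RP^2$.}
Lift $\phi$ to a map into the unit sphere. We need a point $p$ such that each of $r$ disjoint triangles covers $p$ or $-p$. Suppose there is none. We may assume that the drawing together with its antipodal image is in general position.

Define $G_p$ as before, with two changes. A pair is wild if its edge passes through $p$ or $-p$. The direction of $\phi(x)-p$ is replaced by the direction at $p$ of the shortest arc from $p$ to $\phi(x)$. The boundary of a triangle that misses $\pm p$ has winding number zero, so \eqref{eq:none} still holds, with both $\phi(v)$ and $-\phi(v)$ in the role of $\phi(v)$.

To measure directions by angles, remove a point $p_0$ from a sparse face, and project the rest of the sphere stereographically. Such a face exists by Lemma~\ref{lem:vertex}. A small circle around $p_0$ plays the role of the large circle. Indeed, the differences $\theta(u)-\theta(v)$ return to their values after transport around it, and so $\hol=\rot_v$ there for every $v$.

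The argument now goes through as before, except that $W$ may be adjacent to the discs around both $\phi(v)$ and $-\phi(v)$. The field of directions towards $\phi(v)$ has a sink at the first point and a source at the second, and both have index $1$. So the two discrepancies between $\hol$ and $\rot_v$ do not cancel.

\section*{Remarks and open problems}
\begin{enumerate}
\item In the plane, the proof uses only the images of the edges. It shows that, for every drawing of $K_{r,r,r}$ in general position, there are a point $p$ and $r$ vertex-disjoint triangles, each of which passes through $p$ or has non-zero winding number about~$p$.

\item We do not prove anything for $d\geq 3$. The reduction of \cite{BH} still applies there, but it puts the labels on the $(d-1)$-dimensional faces. To continue one would need a substitute for the Gallai--Edmonds theorem in hypergraphs.

\item Blagojevi\'c, Matschke and Ziegler \cite{BMZ} proved a tighter theorem for prime $r$, in which there are $d+1$ colour classes of size $r-1$ and one extra vertex. Sober\'on \cite{Sob} showed that it fails for $r=4$ and $d\geq 3$, even for affine maps. Does it hold in the plane for every $r$? There are then only $3r-2$ vertices, which leaves no room for several of our counting arguments.
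\end{enumerate}

\begin{thebibliography}{99}
\bibitem{BFL} I.~B\'ar\'any, Z.~F\"uredi and L.~Lov\'asz. On the number of halving planes. \emph{Combinatorica}, 10:175--183, 1990.
\bibitem{BL} I.~B\'ar\'any and D.~G. Larman. A colored version of Tverberg's theorem. \emph{J. London Math. Soc. (2)}, 45:314--320, 1992.
\bibitem{BMZ} P.~V.~M. Blagojevi\'c, B.~Matschke and G.~M. Ziegler. Optimal bounds for the colored Tverberg problem. \emph{J. Eur. Math. Soc.}, 17:739--754, 2015.
\bibitem{BH} B.~Bukh and A.~Hubard. On a topological version of Pach's overlap theorem. arXiv preprint, 2017.
\bibitem{Die} R.~Diestel. \emph{Graph Theory}. Springer, fifth edition, 2017.
\bibitem{Kar} R.~N. Karasev. A topological central point theorem. \emph{Topology Appl.}, 159:864--868, 2012.
\bibitem{KM} P.~Keevash and R.~Mycroft. A geometric theory for hypergraph matching. \emph{Mem. Amer. Math. Soc.}, 233, 2015.
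\bibitem{LP} L.~Lov\'asz and M.~D. Plummer. \emph{Matching Theory}. North-Holland, 1986.
\bibitem{SZ} T.~Sch\"oneborn and G.~M. Ziegler. The topological Tverberg theorem and winding numbers. \emph{J. Combin. Theory Ser. A}, 112:82--104, 2005.
\bibitem{Sob} P.~Sober\'on. The topological B\'ar\'any--Larman conjecture for prime numbers. arXiv:2609.37876, 2026.
\bibitem{Zas} T.~Zaslavsky. Biased graphs. I. Bias, balance, and gains. \emph{J. Combin. Theory Ser. B}, 47:32--52, 1989.
\bibitem{ZV} R.~T. \v{Z}ivaljevi\'c and S.~T. Vre\'cica. The colored Tverberg's problem and complexes of injective functions. \emph{J. Combin. Theory Ser. A}, 61:309--318, 1992.
\end{thebibliography}

\end{document}
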